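\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Ad}{{\mathbb A}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\EEE}{{\mathcal E}}
\newcommand{\HHH}{{\mathcal H}}
\newcommand{\LLL}{{\mathcal L}}
\newcommand{\MMM}{{\mathcal M}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\TT}{{\mathbf T}}
\newcommand{\Ex}{{\mathbf E}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fd}{{\mathfrak d}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\Nm}{{\mathrm N}}
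\newcommand{\Qbar}{\overline{\QQ}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Prob}{Prob}

\title{Bad Reduction of Cubic Surfaces with Special Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents
\parskip=4pt

\section{Introduction}

Let $E$ be an elliptic curve with complex multiplication. Its $j$-invariant is an algebraic integer. In geometric terms, at any prime one can find a plane cubic equation for $E$, with algebraic coefficients, whose reduction is smooth. Thus the infinitely many cubic curves with special periods have no bad primes at all.

Now let $S$ be a smooth cubic surface. Allcock, Carlson and Toledo \cite{ACT} attach to it an abelian fivefold, and use this to identify the moduli space of stable cubic surfaces with a quotient of the complex four-ball. Carlson and Toledo \cite{CT} studied the surfaces whose fivefold has complex multiplication. They described those with periods in $\QQ(\sqrt{-3})$, constructed others whose fivefold is simple, and asked about the special values and the arithmetic of the period map, with elliptic curves as the model.

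In this paper we determine what becomes of the integrality of $j$. It survives, away from $3$, for the \emph{cyclic} surfaces $x_3^3=f(x_0,x_1,x_2)$, which inherit it from cubic curves. We prove that these are the only infinite source of examples: \emph{given a finite set of primes, only finitely many non-cyclic CM cubic surfaces over $\Qbar$ have good reduction outside that set.} More precisely, the height of a non-cyclic CM surface is at most a constant times the logarithm of the product of its bad primes. Nothing is assumed about the field of definition, the CM field, the order of endomorphisms, or the simplicity of the fivefold. The result is a case of a theorem on integral CM points of Eisenstein ball quotients of any dimension, which also applies to Picard curves.

The closest earlier work is that of Habegger and Pazuki \cite{HP}. They proved finiteness for genus two curves with good reduction everywhere and CM by the maximal order of a cyclic quartic field containing a fixed real quadratic field. They asked about $S$-integral versions and about other Shimura varieties. On the modular curve, singular moduli that are units or $S$-units were treated in \cite{Ha,BHK,HMR}. For ball quotients, Howard \cite{Ho} computed intersections of special divisors with CM cycles attached to maximal orders, and \cite{KLS} bounds from above the primes dividing invariants of CM Picard curves. We know of no earlier finiteness theorem of the present kind for a ball quotient of dimension greater than one.

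As in \cite{Ha,HP}, we write the height as a sum of local terms and show that each term is small. Those papers use equidistribution. We use instead the period theorem of Masser and W\"ustholz, in the form given by Gaudron and R\'emond \cite{GR}, applied to auxiliary CM abelian varieties. It controls the distance to the nodal locus at the archimedean and $p$-adic places alike. The cusp, where the cyclic surfaces behave differently from the rest, requires a sieve. Sieves were applied to CM points by Khayutin \cite{Kh}. A possible Siegel zero does no harm because it increases the height, as in \cite{GS}.

\section{Statement of results}

\subsection{Notation}
Let $\omega=e^{2\pi i/3}$, $\theta=\omega-\bar\omega$, $k=\QQ(\omega)$ and $\EEE=\ZZ[\omega]$. From now on $E$ is the Fermat curve $\CC/\EEE$. Fix $r\ge2$ and put $g=r+1$. Let $L=\EEE^{r,1}$ be the unimodular hermitian lattice of signature $(r,1)$. Put $V=L\otimes\QQ$ and $Q(\lambda)=\langle\lambda,\lambda\rangle$. Lattices are $\EEE$-modules and subspaces of $V$ are $k$-subspaces, unless we say otherwise. Orthogonal projection to $U$ is written $\pr_U$.

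\subsection{The ball and its abelian varieties}
Let $\BB^r$ be the ball of negative lines in $V_\RR$, let $\Gamma$ be the isometry group of $L$, and put $X=\Gamma\backslash\BB^r$. For $x\in\BB^r$ write $\lambda_x$ for the projection of $\lambda$ to $x$, and set
\[
\|\lambda\|_x^2=Q(\lambda)+2|Q(\lambda_x)|.
\]
Reversing the complex structure on $x$ makes $V_\RR/L$ a principally polarized abelian variety $A_x$ with an action of $\EEE$ of type $(r,1)$. Its Riemann form is a fixed multiple of $\|\cdot\|_x^2$. The variety $X$ is the coarse moduli space of such objects, and so is defined over $k$ \cite{KR1}. We call $x$ a \emph{CM point} if $A_x$ is of CM type. We then put $h(x)=\max(3,h_F(A_x))$, where $h_F$ is the stable Faltings height.

\subsection{Mirrors and modular curves}
Fix a finite nonempty set $\mathsf M$ of positive integers. A \emph{root} is a vector $\lambda\in L$ with $Q(\lambda)\in\mathsf M$, and its \emph{mirror} is $\lambda^\perp\cap\BB^r$. Let $\HHH$ be the union of the mirrors and put $X^\circ=\Gamma\backslash(\BB^r-\HHH)$.

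Over any base, a \emph{root homomorphism} is an $\EEE$-linear map $\lambda:E\to A$ with $\lambda^\dagger\lambda\in\mathsf M$, where $\dagger$ is the adjoint for the polarizations. Since $\Hom_\EEE(E,A_x)=L\cap x^\perp$, the variety $A_x$ admits one exactly when $x\in\HHH$.

For a nondegenerate subspace $U$, let $\Delta(U)$ be the absolute value of the Gram determinant of $L\cap U$. If $U$ is a nondegenerate plane containing a nonzero isotropic vector, its negative lines map onto a curve in $X$. We call this a \emph{modular curve} of discriminant $\Delta(U)$. By reduction theory there are finitely many of each discriminant.

Let $\Delta(x)$ be the least discriminant of a modular curve through $x$, or $\infty$ if there is none. It is invariant under conjugation over $k$. Indeed, such a curve amounts to an $\EEE$-stable abelian surface in $A_x$ of type $(1,1)$ whose polarization has Euler characteristic a norm from $k$, and that Euler characteristic is the discriminant.

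\subsection{Cubic surfaces}
\label{ss:cubic}
For a smooth cubic surface $S$, let $T$ be the cyclic triple cover of $\PP^3$ branched along $S$, and let $J(S)$ be its intermediate Jacobian. Take $r=4$ and $\mathsf M=\{1\}$. Then $S\mapsto J(S)$ is an isomorphism from the moduli space $\MMM_{sm}$ of smooth cubic surfaces onto $X^\circ$, and it extends to an isomorphism from the moduli space of stable surfaces onto $X$ \cite{ACT}. It is defined over $k$ \cite{KR1,Ac}. We say that $S$ has CM if $J(S)$ does. In that case $S$ is defined over $\Qbar$.

A prime $p$ is \emph{good} for $S$ if, for every place of $\Qbar$ above $p$, the surface has a cubic equation over the valuation ring with smooth reduction. Let $N(S)$ be the product of the primes that are not good.

\subsection{New results}

\begin{theorem}
\label{th:cubic}
There is an absolute constant $C$ such that every smooth non-cyclic cubic surface $S$ with CM satisfies
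\[
h_F(J(S))\le C\log 2N(S).
\]
For any finite set of primes, there are only finitely many such surfaces, up to isomorphism over $\Qbar$, for which all other primes are good. On the other hand, infinitely many cyclic cubic surfaces with CM have $N(S)\mid3$.
\end{theorem}

For the general statement, suppose that $X^\circ$ is affine and fix a closed embedding $u=(u_1,\dots,u_l)$ in affine space, defined over $k$. For an algebraic point $x$, let $N(x)$ be the product of the primes $p$ such that $u(x)$ fails to be integral at some place above $p$.

\begin{theorem}
\label{th:general}
Suppose that $X^\circ$ is affine. There are a constant $C$ and finitely many modular curves, each entirely contained in $X^\circ$, such that every CM point $x\in X^\circ$ off these curves satisfies
\[
h(x)\le C\log 2N(x).
\]
Only finitely many CM points off these curves have $N(x)$ dividing a given integer.
\end{theorem}

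\begin{corollary}
\label{cor:picard}
Only finitely many Picard curves $y^3=x^4+ax^2+bx+c$, up to isomorphism over $\Qbar$, have CM Jacobian and potentially good reduction outside a given finite set of primes.
\end{corollary}

Theorem \ref{th:general} rests on three local estimates, which do not require $X^\circ$ to be affine. For $x\in X^\circ$ put
\[
\delta(x)=\min_{\lambda\text{ a root}}|Q(\lambda_x)|,\qquad
Y(x)=\max_{0\ne\lambda\in L}\|\lambda\|_x^{-2}.
\]
These measure the distance to $\HHH$ and the depth in the cusps. If $x$ is a CM point and $\iota:\Qbar\to\Qbar_p$ is an embedding, then $A_x$ extends to an abelian scheme over $\overline\ZZ_p$. Let $\kappa_\iota(x)$ be the supremum of the integers $j\geq 1$ for which it admits a root homomorphism modulo $p^j$, or $0$ if there is none. Write $\avg$ for the average over the conjugates of $x$ over $k$.

\begin{theorem}
\label{th:local}
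Let $x\in X^\circ$ be a CM point and put $h=h(x)$. Then
\begin{itemize}
\item[(a)] $\avg\log^+(1/\delta)\ll\log h$;
\item[(b)] $(\avg\kappa_\iota)\log p\ll\log(ph)$ for all $p$ and $\iota$;
\item[(c)] $\avg Y\ll(\Delta(x)^{-1/3}+o(1))\,h$ as $h\to\infty$.
\end{itemize}
\end{theorem}

Here and below, implied constants and the positive constants $c,C$ depend only on $r$ and $\mathsf M$, and on $u$ where it occurs. They may change from line to line.

\section{The conjugates and the height of a CM point}

\subsection{The CM field}
Fix a CM point $x\in\BB^r$ and put $h=h(x)$. Let $W$ be the smallest subspace with $x\subset W_\RR$, and put $n=\dim W$ and $P=W^\perp$. The space $P$ is positive definite. A subspace is stable under the complex structure of $A_x$ exactly when it contains $W$ or lies in $P$.

The endomorphisms of $W$ that commute with projection to $x$ act faithfully on $x$, so they form a field $K\subset\CC$. The CM condition says that $\dim_KW=1$. We have $K=Fk$ with $F$ totally real of degree $n$, and the adjoint on $K$ is complex conjugation. Define $q:W\to F$ by $\langle bw,w\rangle=\Tr_{F/\QQ}(b\,q(w))$ for $b\in F$. Let $q_1,\dots,q_n$ be its real conjugates, with $q_1$ the negative one. For $w\in W$ and $y\in P$,
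\[
\|w+y\|_x^2=\sum_i|q_i(w)|+Q(y).
\]

Put $\fb=\OOO_K\pr_WL$. Its hermitian dual in $W$ lies in $L$, and equals $\ff\fb$ for an integral ideal $\ff$. If we identify $W$ with $K$, so that $q(w)=\eta w\bar w$, then
\begin{equation}
\label{eq:ff}
\ff^{-1}=\eta\,\fb\bar\fb\,\fd_{K/k},
\end{equation}
where $\fd$ denotes a different. In particular $\bar\ff=\ff$. Let $f$ be the least positive integer in $\ff$. It is also the least positive integer with $f\fb\subset L$. Write $D_F,D_K$ for absolute discriminants, so that $D_K\asymp D_F^2$, and put
\[
D=6fD_F,\qquad\LLL=\log\log3D.
\]

\subsection{The Galois orbit}
Let $\TT$ be the torus of elements of $K$ of norm one to $F$. It acts on $W$, and we let it act trivially on $P$. For $t\in\TT(\Ad_f)$ the lattice $tL$ is unimodular, and the pair $(tL,x)$ defines a point $x_t\in X$. Write $\Ex$ and $\Prob$ for the mean and the probability with respect to Haar measure on $\TT(\QQ)\backslash\TT(\Ad_f)$. A lattice $\Lambda$ in a subspace $U\supset W$ defines an abelian variety $A_\Lambda=U_\RR/\Lambda$.

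\begin{lemma}
\label{le:galois}
Give $A_\Lambda$ a polarization defined by a $\TT$-invariant hermitian form on $U$. Its conjugates over $K$ are the varieties $A_{t\Lambda}$, polarized by the same form, and the average over these conjugates is $\Ex$.
\end{lemma}

\begin{proof}
Apply the main theorem of complex multiplication \cite[\S18]{Sh}. The reflex norm of a finite idele $a$ of $K$ is $\Nm_{K/k}(a)\,\bar a/a$ on $W$ and $\Nm_{K/k}(a)$ on $P$. Since $k$ has class number one, the scalar $\Nm_{K/k}(a)$ does not change the isomorphism class. The map $a\mapsto\bar a/a$ is onto $\TT(\Ad_f)$ by Hilbert's Theorem 90.
\end{proof}

The conjugates of $x$ over $k$ are partitioned into orbits of this kind, all with the same $h$ and $\Delta(x)$. It therefore suffices to prove Theorem \ref{th:local} with $\Ex$ in place of $\avg$.

\subsection{The height}
Let $\chi$ be the quadratic character of $K/F$. Its completed $L$-function is $\xi(s)=(D_K/D_F)^{s/2}\Gamma_\RR(s+1)^nL(s,\chi)$. We treat nonmaximal orders with integral $p$-adic Hodge theory; compare \cite{Mo}.

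\begin{proposition}
\label{pr:height}
We have
\[
h_F(A_x)=\frac2n\,\frac{\xi'}{\xi}(1)+\frac1{2n}\log\Nm\ff+O(\log\log20f).
\]
\end{proposition}

\begin{proof}
Put $L_0=\fb\oplus\pr_PL$. Then $fL_0\subset L\subset L_0$ and $A_{L_0}=A_\fb\times E^{g-n}$. By the case of Colmez's conjecture proved by Yang and Yin \cite{YY},
\[
h_F(A_\fb)=\frac2n\frac{\xi'}{\xi}(1)+O(1).
\]
To see the coefficient, describe a CM type of $K$ by $n$ signs. By \cite{Co} its height is a quadratic form in these signs. The mean over all types is $\bar h=\frac12\xi'(1)/\xi(1)+O(1)$ by \cite{AGHM,YZ}. The type induced from $k$ has height $nh_F(E)$. The $n$ types obtained from it by one sign change are Galois conjugate, so each has height $(4/n)\bar h+(n-4)h_F(E)$.

Let $\varphi:A_L\to A_{L_0}$ be the natural isogeny. Faltings' isogeny formula \cite{Fa} gives
\begin{equation}
\label{eq:isogeny}
h_F(A_L)-h_F(A_{L_0})=-\tfrac12\log[L_0:L]-\sum_{p\mid f}\avg_\iota\log|\det\Lie\varphi|_\iota,
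\end{equation}
where $\iota$ runs over the embeddings in $\Qbar_p$.

Let $O$ be the ring of integers of $\CC_p$. The Hodge--Tate sequence embeds the Lie algebra of an abelian scheme $A$ over $O$ functorially in $T_pA\otimes O$. By Fargues \cite[Th\'eor\`eme II.1.1]{FGL}, its saturation modulo its image is killed by $p^{2/(p-1)}$. We replace the Lie algebras by their saturations. The total error is $O(\sum_{p\mid f}p^{-1}\log p)=O(\log\log20f)$.

Write $V\otimes\CC_p=V_+\oplus V_-$, where $k$ acts on $V_+$ through $\iota$. For any lattice $\Lambda$ there is a corresponding splitting $\Lambda\otimes O=\Lambda_+\oplus\Lambda_-$, up to a bounded error when $p=3$. Put $\tau=\iota|_K$. Let $V_\tau\subset V_+$ and $V_{\bar\tau}\subset V_-$ be the corresponding eigenlines in $W\otimes\CC_p$, and let $\pr_\tau$ be the projection to $V_\tau$. The action of $K\times k$ determines the Lie subspace: it is $(V_+\cap\ker\pr_\tau)\oplus V_{\bar\tau}$. We measure the index of one $O$-lattice in another by $-\log|\det|$.

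The images of $L\otimes O$ and $L_0\otimes O$ under $\pr_\tau$ agree. So on the first summand the index is that of $L_+$ in $L_{0,+}$. Averaged over $\iota$ and summed over $p$, this is $\frac12\log[L_0:L]$.

On the second summand, $(\Lambda\otimes O)\cap V_{\bar\tau}$ is dual to $\pr_\tau(\Lambda^\vee\otimes O)$, where $\Lambda^\vee$ is the hermitian dual. Since $L^\vee=L$ and $L_0^\vee=\ff\fb\oplus(L\cap P)$, the index there is $-\log|\tau(\ff)|$. Averaged and summed, this is $\frac1{2n}\log\Nm\ff$. Substitution in (\ref{eq:isogeny}) finishes the proof.
\end{proof}

\begin{proposition}
\label{pr:L}
We have $\log D\ll h$. With $\sigma_0=1+1/\log D$,
\[
\frac{L(\sigma_0,\chi)}{L(1,\chi)}\ll\frac h{\log D}.
\]
Moreover, $D\to\infty$ as $h\to\infty$, and only finitely many CM points of $X$ have bounded $h$.
\end{proposition}

\begin{proof}
For real $s\ge1$ we have $\xi'(s)/\xi(s)=\sum_\varrho\Re(s-\varrho)^{-1}$, a sum of positive terms over the zeros of $\xi$. Pairing $\varrho$ with $1-\bar\varrho$ gives
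\[
\frac{\xi'}\xi(1)\ge\frac12\sum_\varrho\frac1{1+(\Im\varrho)^2}\ge\frac14\frac{\xi'}\xi(2)=\frac18\log D_F+O(1).
\]
With Proposition \ref{pr:height} this yields $\log D\ll h$ and $\xi'(1)/\xi(1)\ll h$.

By \cite[Lemma 3]{St}, applied to $\zeta_K$, all zeros but at most one real zero $\varrho_0$ satisfy $|1-\varrho|\gg1/\log D$. For these zeros, $\Re(s-\varrho)^{-1}\ll\Re(\sigma_0-\varrho)^{-1}$ on $[1,\sigma_0]$. Since $\xi'(\sigma_0)/\xi(\sigma_0)\ll\log D$, they contribute $O(1)$ to $\log(\xi(\sigma_0)/\xi(1))$. If $\varrho_0$ exists, then $(1-\varrho_0)^{-1}\le\xi'(1)/\xi(1)\ll h$. So it contributes a factor $(\sigma_0-\varrho_0)/(1-\varrho_0)\ll h/\log D$. This proves the second inequality.

Bounded $D$ leaves finitely many $K$ and $\ff$. It therefore bounds $h$, by Proposition \ref{pr:height}, and the number of conjugates of $x$, by Lemma \ref{le:galois}. The last assertions follow from this and the Northcott property of $h_F$.
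\end{proof}

\section{The distance to the mirrors}

\subsection{Short vectors}
Let $(A,\mathcal N)$ be a polarized complex abelian variety. For a proper abelian subvariety $B$, take the least nonzero distance, for the Riemann form, from a period of $A$ to $\Lie B$. Let $\operatorname{ess}(A)$ be the supremum of these numbers over $B$. If $(A,\mathcal N)$ is defined over $\Qbar$ and $\dim A\le g$, the period theorem \cite[Th\'eor\`eme 1.2]{GR} states that
\begin{equation}
\label{eq:GR}
\avg_\sigma\frac{(\deg_{\mathcal N}A)^{1/\dim A}}{\operatorname{ess}(A^\sigma)^2}\ll\max(1,h_F(A),\log\deg_{\mathcal N}A).
\end{equation}
The average is over all conjugates. Since $[K:\QQ]\le2g$, the same bound holds for the conjugates over $K$.

Call a lattice $\Lambda\subset V$ together with a norm $\|\cdot\|$ \emph{admissible} if
\[
\Lambda\cap P=L\cap P,\qquad f\OOO_K\pr_W\Lambda\subset\Lambda,\qquad
\|w+y\|^2=\sum_ic_i|q_i(w)|+Q(y)
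\]
for some real $c_i>0$. We write $\det$ for Gram determinants with respect to $\|\cdot\|^2$. They are covolumes, up to a constant factor.

\begin{proposition}
\label{pr:key}
Let $(\Lambda,\|\cdot\|)$ be admissible, and suppose that $\det(\Lambda\cap U)\ge\mu\ge1$ for all subspaces $U\supset W$. For $0<s\ll1$,
\[
\Prob\big(t\Lambda\text{ contains some }\lambda\notin P\text{ with }\|\lambda\|\le s\big)\ll hs^2\mu^{-1/g}.
\]
The probability is zero if $s<D^{-C}$.
\end{proposition}

\begin{proof}
Assume that the event is not empty. Put $\fa=\OOO_K\pr_W\Lambda$, so that $f\fa\subset\Lambda\cap W\subset\fa$. Any nonzero $w\in t\fa$ satisfies
\begin{equation}
\label{eq:idealmin}
\det\fa\le\det(\OOO_Kw)\ll D_F\prod_ic_i|q_i(w)|.
\end{equation}
Hence $1\le\det(\Lambda\cap W)\le D^Cs^{2n}$. This proves the last assertion, and shows that $D^{-C}\le\det\fa\le D^C$.

By Minkowski's theorem and (\ref{eq:idealmin}), there is $w_0\in\fa$ for which all the $c_i|q_i(w_0)|$ lie in $[D^{-C},D^C]$. Then $[\fa:\OOO_Kw_0]\le D^C$. The covering radius of $\OOO_F$ is at most $D^C$. So there is $\zeta\in F$, with conjugates $c_i\le\zeta_i\le2c_i$, such that $\zeta q(w_0)$ has denominator at most $D^C$. For some positive integer $N\le D^C$, the form $N(\langle\zeta w,w'\rangle+\langle y,y'\rangle)$ is therefore integral on $\Lambda$. It defines a polarization with Riemann form $\asymp N\|\cdot\|^2$.

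Let $P_s$ be the span of the vectors of length at most $s$ in $\pr_P\Lambda=\pr_P(t\Lambda)$. Put $U=W\oplus P_s$ and $A=A_{\Lambda\cap U}$. The degree of $A$ is $\asymp N^{\dim U}\det(\Lambda\cap U)\le D^C$. There is an isogeny of degree at most $f^{2g}$ from $A$ to $A_\fa\times E^{\dim P_s}$. Also $h_F(A_\fa)=h_F(A_\fb)$ by \cite{Co}. So the right side of (\ref{eq:GR}) is $O(h)$.

Suppose that $t\Lambda$ contains $\lambda$ as in the statement. Then $\lambda\in U$. Let $B\subset U$ be the rational homology of a proper abelian subvariety; it need only be a $\QQ$-subspace. If $\lambda$ or $\omega\lambda$ lies outside $B$, it is a period outside $B$ within distance $s$ of $B_\RR$. Otherwise $B\cap\omega B\cap\bar\omega B$ contains $\lambda$, and hence contains $W$. In that case $B$ misses some vector of $\pr_P\Lambda$ of length at most $s$. A lift of this vector to $t\Lambda$ is again a period outside $B$ within distance $s$ of $B_\RR$.

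Thus $\operatorname{ess}(A_{t\Lambda\cap U})^2\ll Ns^2$ whenever the event occurs. Now apply (\ref{eq:GR}) and Lemma \ref{le:galois}.
\end{proof}

We also need a variant for a plane $U\supset W$. If $\lambda\in U$ is nonzero and isotropic, no proper abelian subvariety of $A_{tL\cap U}$ contains both $\lambda$ and $\omega\lambda$ in its homology. The abelian subvariety $A_{L\cap U}$ of $A_x$ has height at most $h+O(\log2\Delta(U))$; see \cite[\S2.3]{GR}. So (\ref{eq:GR}) gives
\begin{equation}
\label{eq:plane}
\Ex\max_{\substack{0\ne\lambda\in tL\cap U\\Q(\lambda)=0}}\|\lambda\|_x^{-2}\ll\frac{h+\log\Delta(U)}{\Delta(U)^{1/2}}\ll h\,\Delta(U)^{-1/3}.
\end{equation}

\subsection{Proof of Theorem \ref{th:local}(a)}
Since $x\notin\HHH$, the lattice $tL\cap P=L\cap P$ has no roots. For $0<\epsilon\le1$ apply Proposition \ref{pr:key} to $L$, with $c_1=1/\epsilon$ and the other $c_i$ equal to $1$. We can take $\mu=1/\epsilon$. A root with $|Q(\lambda_x)|\le\epsilon$ has $\|\lambda\|^2\le Q(\lambda)+2$. Hence
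\[
\Prob(\delta(x_t)\le\epsilon)\ll h\epsilon^{1/g}.
\]
Integrating the minimum of this bound and $1$ against $d\epsilon/\epsilon$ proves (a).

\subsection{Proof of Theorem \ref{th:local}(b)}
Fix $\iota$ and put $O=\overline\ZZ_p$. Let $V'$ be the space of $\EEE$-linear homomorphisms from $E$ to $A_x$ over the residue field, tensored with $\QQ$. It carries the positive hermitian form $\lambda^\dagger\lambda$. The isogeny decomposition of $A_x$ gives $V'=W'\oplus P$, where $W'$ is a vector space over $K$. Comparison with a Tate module shows that $\dim_KW'\le1$.

For $j\ge2$ let $\Lambda_j(t)$ be the module of $\EEE$-linear homomorphisms $E\to A_{tL}$ over $O/p^j$. By rigidity of quasi-isogenies it is a lattice in $V'$. Put $\Lambda_j=\Lambda_j(1)$. For each prime $\ell$, including $p$, the element $t_\ell$ lies in $\Hom(A_L,A_{tL})\otimes\ZZ_\ell$, and its inverse lies in $\Hom(A_{tL},A_L)\otimes\ZZ_\ell$. Therefore $\Lambda_j(t)=t\Lambda_j$.

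By Grothendieck--Messing theory \cite{Me}, a homomorphism modulo $p^j$ between abelian schemes over $O$ induces functorially a map on their de Rham homology over $O$. This map respects the Hodge filtrations modulo $p^j$. The homomorphism lifts to $O$ if the map respects them exactly. An element of $\Lambda_j\cap P$ has a multiple that lifts, so it lifts itself. Thus $\Lambda_j\cap P=L\cap P$, and any root homomorphism lies outside $P$.

If $W'=0$, it follows that $\kappa_\iota(x_t)\le1$. Otherwise choose a $K$-linear isomorphism $W'\cong W$. This makes $\Lambda_j$, with the form $\lambda^\dagger\lambda$, an admissible pair. We claim that
\begin{equation}
\label{eq:pj}
p^j\mid\det(\Lambda_j\cap U)\qquad\text{for every }U\supset W'.
\end{equation}

Write $d$ for this determinant and $m$ for $\dim U$. A basis of $\Lambda_j\cap U$ defines $\varphi:E^m\to A_x$ modulo $p^j$. Let $\varphi':A_x\to E^m$ be $\varphi^\dagger$ followed by the adjugate of the matrix $\varphi^\dagger\varphi$. Since $\dim V'=g$, the reduction of $A_x$ is $\EEE$-linearly isogenous to that of $E^g$, and $\varphi\varphi'$ is $d$ times the projector to $U$. In particular it acts as $d$ on the part of $A_x$ corresponding to $W$.

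On the Hodge filtration of $H_1^{dR}(E)$ the ring $\EEE$ acts through $\bar\iota$. The Hodge filtration of $H_1^{dR}(A_x)$ contains one line on which it acts through $\iota$, and this line belongs to the $W$-part. Let $e$ be a primitive vector on it. Then $\varphi'(e)$ is an $\iota$-eigenvector lying in the Hodge filtration modulo $p^j$. Applying the operator $\omega-\iota(\bar\omega)$ gives $\theta\varphi'(e)\equiv0\pmod{p^j}$. Hence $\theta de\equiv0\pmod{p^j}$. As $d$ is an integer and $\theta$ has valuation at most $1/2$, this proves (\ref{eq:pj}).

Proposition \ref{pr:key} now gives $\Prob(\kappa_\iota(x_t)\ge j)\ll hp^{-j/g}$ for $j\ge2$. Summing the minimum of this bound and $1$ over $j$ proves (b).

\section{The cusp}

By Proposition \ref{pr:L}, Theorem \ref{th:local}(c) follows from the next estimate.

\begin{proposition}
\label{pr:cusp}
We have $\displaystyle\Ex\,Y(x_t)\ll h\Big(\frac{\LLL^C}{\log D}+\Delta(x)^{-1/3}\Big)$.
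\end{proposition}

We may assume that $D$ is large. Call a nonzero $\lambda\in tL$ \emph{short} if $\|\lambda\|_x<1$. The inner product of two short vectors is an element of $\EEE$ of modulus less than one, so it vanishes. The short vectors therefore lie on a single isotropic line, and none is in $P$. Their number in any sublattice is at most a constant times the inverse square of its minimum. Conversely, $Y(x_t)\ll1+\#\{\text{short vectors}\}$. So we must count short vectors on average.

\subsection{Endomorphisms of small norm}
Let $B$ be a large constant, to be fixed at the end. In this section $c$ and $C$ do not depend on $B$, but implied constants may.

Let $\AAA(z)$ be the $k$-algebra generated by the elements of $\End_\EEE(A_x)$ of operator norm at most $z$. These algebras increase with $z$ and have dimension at most $g^2$. So there is $z=D^{B^{-j}}$, with $1\le j\le g^2+1$, such that
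\[
\AAA:=\AAA(z)=\AAA(z^B).
\]
The algebra $\AAA$ is closed under adjoints, hence semisimple, and it preserves $W$ and $P$. Its restriction to $W$ is a subfield $K_1=F_1k$ of $K$, with $F_1\subset F$. Let $\varepsilon$ be the central idempotent of this simple factor. Put
\[
V_2=\varepsilon V=W\oplus P_2,\qquad P=P_2\oplus P_3.
\]
Then $V_2$ is a hermitian space over $K_1$. Let $\ell$ be its dimension and $q_2:V_2\to F_1$ its quadratic form. On $W$ we have $q_2=\Tr_{F/F_1}q$.

The algebra $\AAA$ has a $\QQ$-basis of products of boundedly many generators. The discriminant $M_0$ of this basis for the trace form of $V$ is a nonzero integer with $|M_0|\le z^C$. Restricting the basis to $W$ shows that $D_{F_1}\le z^C$. Elements of $\OOO_{K_1}\varepsilon$ pair integrally with the basis, so $M_0\OOO_{K_1}\varepsilon\subset\End_\EEE(A_x)$. Put $M=|M_0|D_{F_1}\le z^C$. Then
\begin{equation}
\label{eq:M}
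M\OOO_{K_1}\varepsilon L\subset L,\qquad q_2(\varepsilon L)\subset M^{-1}\OOO_{F_1}.
\end{equation}
If $\ell=1$, then $F=F_1$ and $f\mid M$, so $D\le z^C$. For large $B$ this is impossible. Thus $\ell\ge2$. Also
\begin{equation}
\label{eq:gap}
Q(y)>z^B\qquad\text{for }0\ne y\in L\cap P_2.
\end{equation}
Otherwise $v\mapsto\langle v,y\rangle y$ would be an element of $\AAA$ vanishing on $W$ but not on $V_2$.

Let $\Sigma$ be the set of primes dividing $DM$. A subscript $\Sigma$ denotes the product of the completions at these primes. Any product $\prod_{p\in\Sigma}(1+O(1/p))$ is $O(\LLL^C)$. At a prime outside $\Sigma$, the field $K$ is unramified and $L$ is the sum of the self-dual lattices $\fb$, $L\cap P_2$ and $L\cap P_3$.

Suppose that $\ell=2$ and that a short vector has $q_2(\varepsilon\lambda)=0$. Since $Q(\lambda)=0$, it lies in $V_2$. Moreover $F_1=\QQ$, because otherwise $q_2$ is definite at some real place. So $V_2$ defines a modular curve through $x$. By (\ref{eq:plane}) these vectors contribute $O(h\Delta(x)^{-1/3})$ on average. \emph{We discard them from now on.}

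\subsection{Reduction to a sum over $F$}
The \emph{content} of $\lambda\in tL-P$ is the part above $\Sigma$ of the integral ideal $(\OOO_K\pr_W\lambda)(t\fb)^{-1}$. For an ideal $\fc$ supported above $\Sigma$, let $e=e(\fc)$ be its least positive integer, and put
\[
\Lambda_\fc=\{\lambda\in L:\pr_W\lambda\in\fc\fb\}.
\]
With $\|\cdot\|_x$ this lattice is admissible, and it contains $eL$. For $U\supset W$ we have $\Delta(U)\pr_UL\subset L\cap U$. Multiplying by $[L\cap U:\Lambda_\fc\cap U]$ and projecting to $W$ shows that
\begin{equation}
\label{eq:e}
e\mid\det(\Lambda_\fc\cap U).
\end{equation}

Apply Proposition \ref{pr:key} for dyadic $s$ between $D^{-C}$ and $1$. The mean number of short vectors in $t\Lambda_\fc$ is then $O(he^{-1/g}\log D)$. We have $e\ge(\Nm\fc)^{1/2n}$, and $\sum_\fc(\Nm\fc)^{-c}=D^{o(1)}$ for fixed $c>0$. So the contents with $\Nm\fc>z$ contribute at most $hz^{-c}D^{o(1)}\ll h/\log D$.

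Fix $\fc$ with $\Nm\fc\le z$ and put $\Lambda=\Lambda_\fc$. Let $\psi$ be the standard character of $\Ad/\QQ$. We use self-dual measures for the trace forms on $F$ and $F_1$, and for the form $(\lambda,\lambda')=\Tr_{k/\QQ}\langle\lambda,\lambda'\rangle$ on subspaces of $V$. A star denotes the dual lattice for this form.

For $y\in P_\Sigma$, restrict $dw$ to $\{w\in W_\Sigma:w+y\in\Lambda_\Sigma\}$. Push this measure forward by $q$, and average it over translations by $9e^2\fd_{F,\Sigma}^{-1}$. Let $\Psi(\alpha,y)$ be the resulting density on $F_\Sigma$. Its Fourier transform in $\alpha$ vanishes unless $b\in(9e^2)^{-1}\OOO_{F,\Sigma}$, and there it equals
\begin{equation}
\label{eq:G}
G(b,y)=\int_{w+y\in\Lambda_\Sigma}\psi(\Tr b\,q(w))\,dw.
\end{equation}

Let $\Psi_0(\alpha,y)$ be the density obtained without averaging, and using only those $w$ that generate $(\fc\fb)_\Sigma$. We claim that
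\begin{equation}
\label{eq:smooth}
\Psi_0\ll\LLL^C\Psi.
\end{equation}
Since $\ff\fb\subset L$, this set of $w$ is stable under units congruent to $1$ modulo $\ff$. Their norms include all units of $\OOO_{F,\Sigma}$ congruent to $1$ modulo $3\ff$: the extension $K/F$ is unramified away from $3$, and above $3$ one takes a square root. So $\Psi_0$ is invariant under these units.

On its support, $\alpha$ generates $\fc\bar\fc(\ff\fd_{K/k})^{-1}$, by (\ref{eq:ff}). Hence $a/\alpha\in3\ff$ for $a\in9e^2\fd_{F,\Sigma}^{-1}$. The element $1+a/\alpha$ is a unit for a proportion at least $\prod_{\fp\mid DM}(1-1/\Nm\fp)$ of such $a$, and for them $\Psi_0(\alpha+a,y)=\Psi_0(\alpha,y)$. This proves (\ref{eq:smooth}).

We now unfold the mean over $t$. Give the maximal compact subgroup of $\TT(\Ad_f)$ volume one. By Hilbert's Theorem 90 the class number of $\TT$ is at least $2^{-n}$ times the relative class number of $K/F$. The class number formula then gives
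\[
\vol\big(\TT(\QQ)\backslash\TT(\Ad_f)\big)\gg D_F^{1/2}L(1,\chi).
\]
The $\TT(\QQ)$-orbits on $V-P$ are free, and are determined by the invariants $(\alpha,y)=(q(\pr_W\lambda),\pr_P\lambda)$. Each orbit contributes the volume of the set of $t\in\TT(\Ad_f)$ for which $\lambda$ lies in $tL$ with content $\fc$. This volume is a product of local factors.

At $\Sigma$ we have $dw=\gamma\,d\alpha\,dt$ for a constant $\gamma$. Evaluating on an orbit of $\OOO_{K,\Sigma}^\times$ gives $\gamma\gg(D_F/D_K)^{1/2}\LLL^{-C}$. The factor at $\Sigma$ is $\Psi_0(\alpha,y)/\gamma$.

At $p\notin\Sigma$ the factor vanishes unless $\alpha$ and $y$ are integral. It is at most the number of integral ideals of $K_p$ with relative norm $(\alpha)$. Let $\chi_k$ be the quadratic character of $k$, and define a multiplicative function by
\[
\rho(p)=1+\chi_k(p),\qquad\rho(p^j)=(j+1)^n\quad(j\ge2).
\]
The product of the factors outside $\Sigma$ is at most $\rho(N_\alpha)$, where $N_\alpha$ is the part of $|\Nm_{F/\QQ}\alpha|$ prime to $\Sigma$.

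Fix a smooth compactly supported function $\phi\ge0$ of $\alpha\in\RR^n$ and $Q(y)$, with $\phi\ge1$ where $\sum|\alpha_i|+Q(y)\le1$. For $y=y_2+y_3$ put
\[
\beta(\alpha,y)=\Tr_{F/F_1}\alpha+q_2(y_2).
\]
We have shown that the mean number of remaining short vectors of content $\fc$ is
\begin{equation}
\label{eq:unfold}
\ll\frac{\LLL^C}{L(1,\chi)}\sum_{\alpha\ne0,\ y}\phi(\alpha,y)\Psi(\alpha,y)\rho(N_\alpha).
\end{equation}
Here and below $\alpha\in F$ and $y\in P$ are integral outside $\Sigma$. Terms with $\beta=0$ are omitted if $\ell=2$. On the support of the sum, $N_\alpha\le D^C$, $y_3\in\pr_{P_3}L$, and $\beta\in M^{-1}\OOO_{F_1}$ by (\ref{eq:M}). At most $z^C$ pairs $(\beta,y_3)$ occur.

\subsection{Distribution in residue classes}
Fix such a pair $(\beta,y_3)$. Push the measures $\phi\,d\alpha\,dy_2$ and $\Psi\,d\alpha\,dy_2$ forward by the map $\beta(\alpha,y)$. Let $Z_\infty$ and $Z_\Sigma$ be the resulting densities at $\beta$, and put $Z_\fc(\beta,y_3)=Z_\infty Z_\Sigma$.

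For $p\notin\Sigma$, choose $y_2$ uniformly in $(L\cap P_2)_p$. Then choose $\alpha\in\OOO_{F,p}$ uniformly subject to $\beta(\alpha,y)=\beta$. Let $\nu(p^j)$ be the probability that $p^j\mid\Nm\alpha$. Put $\nu(p^j)=0$ for $p\in\Sigma$, and extend $\nu$ multiplicatively.

\begin{lemma}
\label{le:level}
For $d\le z^2$ prime to $\Sigma$,
\[
\sum_{\substack{\alpha,\,y_2\\\beta(\alpha,y)=\beta,\ d\mid\Nm\alpha}}\phi(\alpha,y)\Psi(\alpha,y)=\nu(d)Z_\fc(\beta,y_3)+O(z^{C-B/2}).
\]
The sum includes $\alpha=0$.
\end{lemma}

\begin{proof}
The values of $\beta(\alpha,y)$ and of $y_3$ are $M^{-1}$-separated. So we can impose the conditions on them by multiplying $\phi$ by smooth cutoffs. The new $\phi$ has derivatives of order $j$ bounded by $O_j(z^{Cj})$.

Apply adelic Poisson summation in $\alpha$. The frequencies $b$ lie in $(9e^2d)^{-1}\OOO_F$. Those with a conjugate larger than $z^C$ contribute less than any power of $z$, and $O(z^C)$ remain. The term of frequency $b$ is a constant of modulus at most one times
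\[
S_b=\sum_y\hat\phi(b,y)G(b,y).
\]

\emph{Frequencies $b\notin F_1$.} Expand $|S_b|^2$ using (\ref{eq:G}), and write the two variables as $w+y$ and $w+y+w_1+y_1$. The phase is then linear in $w$, namely $\psi((bw_1,w))$. Apply Poisson summation in $y$. For a frequency $y'$, the integral over $\Lambda_\Sigma$ has modulus at most one. It vanishes unless $bw_1+y'\in\Lambda_\Sigma^*\subset(3e)^{-1}L_\Sigma$. Put $b'=3edb$ and $y''=3edy'$, which are integral outside $\Sigma$. We obtain
\[
|S_b|^2\ll\sum_{y_1,y''}\phi_1(y_1,y'')\vol\{w_1\in W_\Sigma:w_1+y_1\in L_\Sigma,\ b'w_1+y''\in L_\Sigma\},
\]
where $\phi_1$ is bounded and decays rapidly beyond radius $z^C$.

Let $W_{b'}\subset V^2$ be the graph of $b'$ on $W$. The volume vanishes unless $(y_1,y'')$ lies in the projection to $P^2$ of $L^2\cap(W_{b'}\oplus P^2)$. When nonzero, it is $O(z^C/\det(L^2\cap W_{b'}))$. By Minkowski's second theorem, for any lattice $\Lambda'$ the number of its points in a ball of radius $R\ge1$ is
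\begin{equation}
\label{eq:count}
\ll R^C\max_{I'}\det(\Lambda'\cap I')^{-1},
\end{equation}
where $I'$ runs over subspaces, including $0$. It follows that
\[
|S_b|^2\ll z^C/\det(L^2\cap I)\quad\text{for some }I=W_{b'}\oplus I',\ I'\subset P^2.
\]

The space $I$ defines an abelian subvariety of $A_x^2$. So the entries of $\det(L^2\cap I)\pr_I$ lie in $\End_\EEE(A_x)$, and they have norm at most $\det(L^2\cap I)$. On $W$, two entries of $\pr_I$ are $1/(1+b'^2)$ and $b'/(1+b'^2)$. Their ratio is not in $K_1$, so they cannot both come from $\AAA$. Hence $\det(L^2\cap I)>z^B$, and $S_b\ll z^{C-B/2}$.

\emph{Frequencies $b\in F_1$.} Insert the factor $\psi(\Tr b\,q_2(y_2))$, which equals one on rational points, and apply Poisson summation in $y_2$. At $\Sigma$ the term of frequency $y'\in P_2$ is the integral of
\[
\psi\big(\Tr b\,q_2(v)+(y',v)\big)\quad\text{over}\quad\{v\in V_{2,\Sigma}:v+y_3\in\Lambda_\Sigma\}.
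\]
By (\ref{eq:M}), both the domain and the quadratic phase are invariant under $9e^2dM^2(L\cap V_2)_\Sigma$. The same holds for the integrals over $y_2$ outside $\Sigma$. So the term vanishes unless $27e^2dM^3y'\in L\cap P_2$. By (\ref{eq:gap}), nonzero frequencies then have length at least $z^{B/2-C}$. For large $B$ their total contribution is negligible.

What remains is the sum over $b\in F_1$ of the Fourier transform of the pushforward of our adelic test function by $\beta(\alpha,y)$. By Poisson summation on $F_1$, this is the sum of the pushforward over $F_1$. The cutoff leaves only the point $\beta$, where the value is $\nu(d)Z_\infty Z_\Sigma$.
\end{proof}

Call $p\notin\Sigma$ \emph{exceptional} if $\ell=2$ and $p\mid\Nm_{F_1/\QQ}\beta$. Since $\beta\ne0$ when $\ell=2$, the product of the exceptional primes is at most $D^C$. Let $n_p$ be the number of primes of $F$ of norm $p$.

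\begin{lemma}
\label{le:density}
For all $p$ we have $\nu(p^j)\ll(j+1)^Cp^{-\lceil j/2\rceil}$. If $p\notin\Sigma$ is not exceptional, then $\nu(p)=n_p/p+O(p^{-2})$ and $\nu(p^2)\ll p^{-2}$.
\end{lemma}

\begin{proof}
Put $m=[F:F_1]$ and $s=\dim_{K_1}P_2$, so that $m+s=\ell\ge2$. For an ideal $\fa$ of $\OOO_{F,p}$ put $\fa_1=\Tr_{F/F_1}\fa$. Then $\Nm\fa_1\le(\Nm\fa)^{1/m}$, and
\[
\Prob(\alpha\in\fa)=\frac{\Nm\fa_1}{\Nm\fa}\Prob\big(q_2(y_2)\equiv\beta\bmod\fa_1\big).
\]

If $s=0$, this is at most $(\Nm\fa)^{-1+1/m}$. If in addition $m=2$ and $p$ is not exceptional, it vanishes unless $\fa_1=(1)$.

If $s\ge1$, the form $q_2$ is a sum of $s$ unramified norm forms. It takes a given value modulo a prime power $\fq^j$ with probability at most $2(j+1)\Nm\fq^{-j}$. For $j=1$ the probability is $(1+O(1/p))/\Nm\fq$, provided that $s\ge2$ or the value is a unit.

Thus, for $\Nm\fa=p^i$, we always have $\Prob(\alpha\in\fa)\ll(i+1)^Cp^{-\lceil i/2\rceil}$. For non-exceptional $p$ this probability is $1/p+O(p^{-2})$ when $i=1$, and $O(p^{-2})$ when $2\le i\le n+1$. Finally, $p^j\mid\Nm\alpha$ implies that $\alpha\in\fa$ for some $\fa$ with $p^j\le\Nm\fa<p^{j+n}$. The lemma follows, using inclusion--exclusion for $\nu(p)$.
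\end{proof}

\subsection{The sieve}
The next lemma is the argument of Erd\H{o}s and Shiu \cite{Shiu}, for a weighted sequence.

\begin{lemma}
\label{le:sieve}
Fix $B'$. Let $\rho,\nu\ge0$ be multiplicative, with $\rho(p^j)\le(j+1)^C$ and $\nu(p^j)\ll(j+1)^Cp^{-\lceil j/2\rceil}$. Let $a_N\ge0$ be finitely supported. Suppose that $\sum_{d\mid N}a_N=\nu(d)Z+O(R)$ for $d\le z^2$, where $Z\ge0$. Then
\[
\sum_{N\le z^{B'}}\rho(N)a_N\ll_{B'}Z\exp\Big(\sum_{p\le z}\big((\rho(p)-1)\nu(p)+\rho(p^2)\nu(p^2)\big)\Big)+z^3R.
\]
\end{lemma}

\begin{proof}
List the exact prime power divisors of $N$ in increasing order of the primes. Let $d$ be the longest initial product that is at most $z$. Let $p_*$ be the next prime, or $\infty$ if $d=N$.

For $i\ge8$, consider the multiples of a given $d$ having no prime factor up to $z^{1/i}$ other than those of $d$. By the upper bound sieve \cite[Ch.~6]{IK}, their total weight is
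\begin{equation}
\label{eq:brun}
\ll Z\nu(d)\,i^C\prod_{p\mid d}(1+C/p)\,\exp\Big(-\sum_{p\le z}\nu(p)\Big)+zR.
\end{equation}
If $p_*>z^{1/8}$, then $\rho(N)\ll\rho(d)$. Multiplying (\ref{eq:brun}) by $\rho(d)$ and summing over $d$ gives the required bound.

Suppose next that $d>z^{1/2}$ and $\log z<p_*\le z^{1/8}$. Then $z^{1/(i+1)}<p_*\le z^{1/i}$ for some $i$ with $8\le i\le\log z/\log\log z$, and $\rho(N)\le\exp(CB'i)\rho(d)$. Use (\ref{eq:brun}) with $i+1$. In the sum over $d$ insert the factor $(d/z^{1/2})^{\sigma}\geq1$, where $\sigma=B''i/\log z$ and $B''$ is a large constant. The primes of $d$ are at most $z^{1/i}$, so the Euler product grows by a factor bounded in terms of $B''$. We gain $\exp(-B''i/2)$, and the sum over $i$ converges.

In the remaining cases $N$ has a divisor in $(z^{1/2},z]$ of one of two kinds. Either all its primes are at most $\log z$, or it is a power of a prime $p\le z^{1/8}$. The sum of $\nu$ over such divisors is at most $z^{-1/8+o(1)}$; for the first kind insert $(d/z^{1/2})^{1/4}$. Since $\rho(N)\le z^{o(1)}$, these cases are negligible. All the error terms together are $O(z^3R)$.
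\end{proof}

Apply this to the terms of (\ref{eq:unfold}) with given $(\beta,y_3)$, grouped by the value of $N_\alpha$. To $\alpha=0$ assign the product of all $d\le z^2$ prime to $\Sigma$. The hypotheses hold by Lemmas \ref{le:level} and \ref{le:density}. Since $\log z\asymp\log D$, the exponential is
\[
\ll\LLL^C\exp\Big(\sum_{p\le D}\chi_k(p)n_p/p\Big)\ll\LLL^CL(\sigma_0,\chi).
\]
So the sum of (\ref{eq:unfold}) over $\Nm\fc\le z$ is
\begin{equation}
\label{eq:sieved}
\ll\frac{\LLL^C}{L(1,\chi)}\Big(L(\sigma_0,\chi)\sum_\fc\sum_{\beta,y_3}Z_\fc(\beta,y_3)+z^{C-B/2}\Big).
\end{equation}

\subsection{The total mass}

\begin{lemma}
\label{le:mass}
We have $\sum_\fc\sum_{\beta,y_3}Z_\fc(\beta,y_3)\ll\LLL^C$.
\end{lemma}

\begin{proof}
The density $Z_\infty$ is bounded, and vanishes unless $\beta$ and $y_3$ are bounded. Majorize it by a fixed function of $\beta$ with compactly supported Fourier transform. Poisson summation in $\beta$ then bounds the inner sum by a constant times
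\[
\sum_b\sum_{Q(y_3)\ll1}|G_2(b,y_3)|,\qquad
G_2(b,y_3)=\int_{v+y_3\in\Lambda_\Sigma}\psi(\Tr b\,q_2(v))\,dv.
\]
Here $b\in F_1$ is integral outside $\Sigma$ and has bounded conjugates, and $v\in V_{2,\Sigma}$. We may as well integrate over all finite adeles. For a lattice write $\vol=\prod_p\vol_p$ for the volume of its completion. This is the reciprocal of its covolume.

Let $\fa$ be the denominator ideal of $b$ in $F_1$. Put
\[
\Lambda_2=\Lambda\cap V_2,\qquad R=\{v\in\Lambda_2:bv\in\Lambda_2^*\},\qquad
\Lambda^b=\{\lambda\in\Lambda:(bR,\lambda)\subset\ZZ\}.
\]
Expanding the square gives $|G_2|^2\le\vol\Lambda_2\vol R$. Translating $v$ by elements of $R$ shows that the $y_3$ with $G_2\ne0$ lie in one coset of $\pr_{P_3}\Lambda^b$.

By (\ref{eq:count}) there is therefore a subspace $P'\subset P_3$ such that, with $U=V_2\oplus P'$ and $\Lambda'=\Lambda^b\cap U$,
\[
\sum_{y_3}|G_2(b,y_3)|\ll\prod_p\upsilon_p,\qquad
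\upsilon_p^2=\vol_p\Lambda_2\,\vol_pR\,(\vol_p\pr_{P'}\Lambda')^2.
\]
We bound $\upsilon_p$ in two ways. Since $\Lambda'\cap V_2=\Lambda_2$,
\[
\vol_p\Lambda'=\vol_p\Lambda_2\,\vol_p\pr_{P'}\Lambda'=\vol_p\pr_{V_2}\Lambda'\,\vol_p(\Lambda'\cap P').
\]
As $R\subset\Lambda_2$, the first equality and (\ref{eq:e}) give $\upsilon_p\le\vol_p\Lambda'\le|e|_p$.

Next, $\Lambda'\cap P'$ pairs integrally with $\pr_{P'}\Lambda'$, and $\pr_{V_2}\Lambda'$ pairs integrally with $R+bR$. So the second equality gives
\[
\upsilon_p^2\le\vol_pR\,\vol_p\pr_{V_2}\Lambda'\le\frac{\vol_pR}{\vol_p(R+bR)}\le|\Nm\fa|_p^{2\ell}.
\]
In the last step we used that the index of $R_p$ in $R_p+bR_p$ is at least the product of $\max(1,|b_i|_p)$ over the eigenvalues $b_i$ of $b$. Each conjugate of $b$ occurs $2\ell$ times. Since $\ell\ge2$,
\[
\upsilon_p\le\min(|e|_p,|\Nm\fa|_p^2).
\]

There are $O(\Nm\fa)$ elements of $\fa^{-1}$ with bounded conjugates, because a nonzero difference of two of them has norm at least $1/\Nm\fa$. Summing over $\fa$ and $\fc$, we obtain the bound
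\[
\prod_{p\in\Sigma}\ \sum_{i,j\ge0}(i+1)^C(j+1)^Cp^{\,i-\max(j,2i)}=\prod_{p\in\Sigma}\big(1+O(1/p)\big)\ll\LLL^C.\qedhere
\]
\end{proof}

Now fix $B$ so large that the error term in (\ref{eq:sieved}) is $O(1/z)$. Since $L(\sigma_0,\chi)\gg(\log D)^{-n}$, that term can be absorbed. By Lemma \ref{le:mass} and Proposition \ref{pr:L}, the quantity (\ref{eq:sieved}) is $O(\LLL^Ch/\log D)$. This proves Proposition \ref{pr:cusp} and completes the proof of Theorem \ref{th:local}.

\section{Proof of the second theorem}

We first compare the sizes of the coordinates $u_i$ with $\delta$, $Y$ and $\kappa_\iota$.

\begin{lemma}
\label{le:compare}
Let $u$ be a regular function on $X^\circ$, defined over $k$.
\begin{itemize}
\item[(a)] For $x\in X^\circ(\CC)$ we have $\log^+|u(x)|\ll1+Y(x)+\log^+(1/\delta(x))$.
\item[(b)] For a CM point $x\in X^\circ$ we have $\log^+|\iota u(x)|_p\ll(1+\kappa_\iota(x))\log p$.
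\item[(c)] For $p$ outside a finite set depending only on $u$, the number $\iota u(x)$ is integral whenever the reduction of $A_x$ admits no root homomorphism.
\end{itemize}
\end{lemma}

\begin{proof}
(a) On a compact subset of $\BB^r$ this holds because $u$ has poles of finite order along finitely many mirrors.

At a cusp write $L=L_1\oplus\EEE^2$, with $L_1$ definite and
\begin{equation}
\label{eq:cuspcoords}
Q(v,a,b)=Q(v)+a\bar b+\bar ab.
\end{equation}
The cusp is spanned by $e=(0,0,1)$. Let $x$ be spanned by $(w,1,\zeta)$, of norm $-y$. Then $\|e\|_x^2=2/y$, so $y\le2Y(x)$. A neighborhood of the cusp is covered by a region in which $w$ and $\Im\zeta$ are bounded and $y$ is large. There $w$ and $s=\exp(2\pi\zeta/\sqrt3)$ are coordinates on a chart of the toroidal compactification, and $-\log|s|\ll y$.

If the mirror of $\lambda$ passes through $x$, then $|\langle\lambda,e\rangle|^2\le2Q(\lambda)/y<1$, so $\lambda\perp e$. Thus only finitely many mirrors meet the region. Each has an affine equation $l(w)=0$, with $|l(w)|^2=y|Q(\lambda_x)|\ge\delta(x)$. The product of $u$ with a power of $s\prod l(w)$ is bounded, and (a) follows.

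(b), (c) Work over the integers of a number field over which $E$ has good reduction everywhere. Take the fine moduli schemes of our abelian varieties with level $3$ and with level $4$ structure, and in each the closure of the generic fiber. Cover these by finitely many affine schemes $\operatorname{Spec}R$. The abelian scheme $A_x$ over $O=\overline\ZZ_p$ comes from an $O$-point of one of them.

Root homomorphisms are represented by a finite unramified $R$-algebra $R'$ \cite[\S2]{KR2}. Let $\varphi_1,\varphi_2,\dots$ be finitely many generators of the zeroth Fitting ideal of the $R$-module $R'$. On the generic fiber their common zero set is the preimage of $X-X^\circ$. So there are positive integers $c_0,N_0$ with $c_0\varphi_i^{N_0}u\in R$ for all $i$.

Since $O$ is strictly henselian, $R'\otimes_RO$ is a product of boundedly many rings $O/(a_j)$. Each $a_j$ has valuation less than $\kappa_\iota(x)+1$. Fitting ideals commute with base change, so $\max_i|\varphi_i(x)|_p=\prod_j|a_j|_p$. This proves (b). In case (c) the product is empty, so $\iota u(x)$ is integral if $p\nmid c_0$.
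\end{proof}

\noindent{\bf Proof of Theorem \ref{th:general}.}
Let $x\in X^\circ$ be a CM point, and put $h=h(x)$ and $N=N(x)$. The standard comparison of $h_F$ with Weil heights on moduli \cite{Fa} shows that $h\ll1+h_W(u(x))$, where $h_W$ is the Weil height. Only the archimedean places and the places above divisors of $N$ contribute to $h_W(u(x))$. By Lemma \ref{le:compare} and Theorem \ref{th:local},
\[
h\ll\big(\Delta(x)^{-1/3}+o(1)\big)h+\log h+\sum_{p\mid N}\log(ph).
\]
So there is a constant $\Delta_0$ such that, if $\Delta(x)>\Delta_0$,
\begin{equation}
\label{eq:final}
h\ll\log h+\sum_{p\mid N}\log(ph).
\end{equation}

There are finitely many modular curves of discriminant at most $\Delta_0$. Those contained in $X^\circ$ are the exceptions in the theorem. Let $Z$ be one of the others, and suppose that it meets $X^\circ$. We prove (\ref{eq:final}) for CM points $x\in Z\cap X^\circ$, ignoring the finitely many singular points of $Z$.

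On the smooth compactification of $Z$ choose a point lying over $X-X^\circ$. Let $v$ be a nonconstant function over $\Qbar$ with its only pole at that point. Then $h\ll1+h_W(v(x))$. The function $v$ is integral over the coordinate ring of $Z\cap X^\circ$. So at each place $\log^+|v(x)|$ is bounded by a multiple of $\max_i\log^+|u_i(x)|$, plus a constant that vanishes at almost all places.

Each of the finitely many conjugates of $v$ is bounded outside a compact subset of $X$, and on such a subset $Y$ is bounded. Hence the archimedean part of $h_W(v(x))$ is $O(1+\avg\log^+(1/\delta))$. Parts (a) and (b) of Theorem \ref{th:local} again give (\ref{eq:final}).

In (\ref{eq:final}), the primes $p\le\sqrt h$ contribute $O(\sqrt h\log h)$ and the others contribute $O(\log N)$. Therefore $h\ll\log2N$. The finiteness statement follows from Proposition \ref{pr:L}. \qed

\section{Cubic surfaces and Picard curves}

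It remains to find the modular curves that avoid the mirrors. Take $\mathsf M=\{1\}$.

\begin{proposition}
\label{pr:curves}
If $r=2$ or $3$, no modular curve is contained in $X^\circ$. If $r=4$ there is exactly one, namely the locus of smooth cyclic cubic surfaces.
\end{proposition}

\begin{proof}
Let the plane $U$ define such a curve. Use the coordinates (\ref{eq:cuspcoords}) with $e\in U$. A definite unimodular Eisenstein lattice of rank at most three is standard, so $L_1=\EEE^{r-1}$. The plane $U$ is spanned by $e$ and $(w,1,0)$ for some $w\in k^{r-1}$.

The trace $\EEE\to\ZZ$ is onto. So for each $v\in\EEE^{r-1}$ there is a root $\lambda=(v,1,b)$. Its projection to $U^\perp$ has norm $|v-w|^2$, so its projection to $U$ has norm $1-|v-w|^2$. If this is positive, the mirror of $\lambda$ meets the curve. Hence $|v-w|^2\ge1$ for all $v\in\EEE^{r-1}$.

The squared distance from a complex number to $\EEE$ is at most $1/3$, with equality only on $\pm\theta^{-1}+\EEE$. So $r=4$, and each coordinate of $w$ is congruent to $\pm\theta^{-1}$. The group $\Gamma$ contains the sign changes of $\EEE^3$. It also contains the maps
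\[
(v,a,b)\mapsto(v+av_0,\ a,\ b-\langle v,v_0\rangle+ab_0),\qquad b_0+\bar b_0=-Q(v_0),
\]
which translate $w$ by any $v_0\in\EEE^3$. Thus there is at most one such curve.

Now let $S$ be cyclic. Its threefold has an equation $\Phi=y^3-x_3^3+f(x_0,x_1,x_2)$, with the automorphism $\tau:x_3\mapsto\omega x_3$. Let subscripts denote eigenspaces for $y\mapsto\omega y$, and let $\Omega$ be the projective volume form. The residues of $x_i\Omega/\Phi^2$ form a basis of $H^{2,1}_\omega$, and that of $y\Omega/\Phi^2$ spans $H^{2,1}_{\bar\omega}$. So $\tau$ has eigenvalues $\omega,\omega,\omega,\bar\omega$ on $H^{2,1}_\omega$ and eigenvalue $\bar\omega$ on $H^{1,2}_\omega$. Its $\bar\omega$-eigenspace is thus a $k$-rational plane $U$ of signature $(1,1)$ containing the period line.

The smooth cyclic surfaces form a connected family, so their periods lie on the irreducible curve in $X$ defined by $U$. When $f$ degenerates in the Hesse pencil, the surface tends to $x_3^3=x_0x_1x_2$, which is the cusp \cite{ACT}. So the cyclic locus is a closed noncompact curve in $X$. It is therefore the whole curve defined by $U$, and noncompactness forces $U$ to be isotropic.
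\end{proof}

\noindent{\bf Proof of Theorem \ref{th:cubic}.}
The variety $\MMM_{sm}\cong X^\circ$ is affine. Its coordinate ring has finitely many generators $u_i$, each the quotient of an invariant with integer coefficients by a power of the discriminant. If a cubic equation has smooth reduction, its discriminant is a unit, and so the $u_i$ are integral. Thus $N(x)$ divides $N(S)$. The first two assertions follow from Theorem \ref{th:general} and Proposition \ref{pr:curves}.

The modular curve of cyclic surfaces contains infinitely many CM points, for instance those given by negative lines defined over $k$. For a cyclic surface, the section $y=x_3$ of $T$ is a cone over the plane cubic $f=0$. Its lines give a nonconstant map from that cubic to $J(S)$ \cite{CG}. So if $S$ has CM, then the plane cubic has CM, and at any place it has an equation $f$ with smooth reduction. Away from $3$ the surface $x_3^3=f$ then has smooth reduction too. \qed

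\medskip
\noindent{\bf Proof of Corollary \ref{cor:picard}.}
For $r=2$, the Jacobian identifies $X^\circ$ with the moduli space of Picard curves \cite{Hz}. This is the complement of the discriminant in $\PP(2,3,4)$, so it is affine. A root homomorphism splits off $E$ as a principally polarized factor, which is impossible for the Jacobian of a smooth curve of genus three. By Lemma \ref{le:compare}(c), $N(x)$ therefore divides a fixed integer for all the curves in question. Now apply Theorem \ref{th:general} and Proposition \ref{pr:curves}. \qed

\section{Problems}

We close with some questions that the proofs leave open.

\begin{itemize}
\renewcommand{\labelitemi}{$\circ$}
\parskip4pt
\item {\it List the non-cyclic CM cubic surfaces whose bad primes divide $6$.} The list is finite by Theorem \ref{th:cubic}. Finding it would need explicit constants, which we have not computed.

\item {\it Find the true size of $N(S)$.} Theorem \ref{th:cubic} and Proposition \ref{pr:L} give $2N(S)\ge D^c$. The factorizations of singular moduli suggest that even $\log N(S)$ grows like a power of $D$.

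\item {\it Treat the other occult period maps.} Cubic threefolds and curves of genus three and four lead to lattices that are not unimodular, or to the Gaussian integers \cite{KR1}. Which modular curves avoid their discriminants?

\item {\it Allow divisors that are not special.} Parts (a) and (b) of Theorem \ref{th:local} use the fact that a point near a mirror carries an approximate homomorphism. We do not know a substitute for this along a general divisor.
\end{itemize}

\end{document}
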